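# Lifetime and long-time propagation of chaos for the supercritical Keller–Segel particle system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ Brownian particles on the square torus, attracting each other through the two-dimensional Coulomb potential without cutoff, with mean-field coupling $\chi\in(8\pi,4\pi^2)$. In this range the Gibbs measure has infinite mass and the particles collapse, although the uniform density is a stable solution of the limiting Keller–Segel equation. For initial data in its basin of attraction, we prove that the collapse time is asymptotically exponentially distributed on a time scale $e^{N\Lambda+o(N)}$, where $\Lambda$ is the free energy barrier, and that propagation of chaos holds uniformly in time until the collapse. A key step is to show that the stationary equation has no stable non-constant solution in this range.

**Résumé.** Nous étudions le système de particules de Keller–Segel sans troncature sur le tore carré, pour $\chi\in(8\pi,4\pi^2)$. Partant du bassin d'attraction de la densité uniforme, le temps d'effondrement est asymptotiquement exponentiel et vérifie la loi d'Arrhenius, et la propagation du chaos est uniforme en temps jusqu'à l'effondrement.

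## 1 Overview

Let $\mathbb T=(\mathbb R/\mathbb Z)^2$ and let $G$ be the zero-mean solution of $-\Delta G=\delta_0-1$, so that $G(x)=-\frac1{2\pi}\ln|x|+O(1)$ near $0$. We study particles $\mathbf X_t=(X^1_t,\dots,X^N_t)$ on $\mathbb T$ which formally solve
$$dX^i_t=\frac\chi N\sum_{j\ne i}\nabla G(X^i_t-X^j_t)\,dt+\sqrt2\,dB^i_t. \tag{1}$$
This is the Keller–Segel particle system, also known as the attractive log gas or the two-dimensional self-gravitating Brownian gas. Its formal mean-field limit
$$\partial_t\rho_t=\Delta\rho_t-\chi\nabla\cdot(\rho_t\nabla G*\rho_t) \tag{2}$$
is the Wasserstein gradient flow of the free energy
$$\mathcal F(\mu)=H(\mu)-\frac\chi2\mathcal E(\mu),\qquad H(\mu)=\int\mu\ln\mu,\qquad \mathcal E(\mu)=\iint G(x-y)\mu(dx)\mu(dy),$$
with $\mathcal F=+\infty$ when $H=+\infty$. The system (1) is reversible for the unnormalized Gibbs measure
$$m_N=w_N(\mathbf x)\,d\mathbf x,\qquad w_N(\mathbf x)=\exp\Big(\frac\chi N\sum_{i<j}G(x_i-x_j)\Big).$$

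**Known convergence results.** The mean-field limit has been studied for $\chi\le8\pi$ by Fournier and Jourdain [12], Bresch, Jabin and Wang [4] and Tardy [24]. Chodron de Courcel, Rosenzweig and Serfaty [10] proved that it is uniform in time at high enough temperature.

For $\chi>8\pi$, $\mathcal F$ is unbounded below and $m_N$ has infinite mass. Fournier and Tardy [13] showed that, in the plane, the system then explodes by forming a cluster of $\lceil8\pi N/\chi\rceil$ particles. On the torus, however, the uniform density $\rho_*\equiv1$ is stable for (2) as long as $\chi<4\pi^2$ [10], and it is a local minimizer of the associated variational problem [22].

**Metastability.** For $8\pi<\chi<4\pi^2$, a system started near $\rho_*$ can thus collapse only through a rare fluctuation. For self-gravitating Brownian particles, Chavanis [9] argued on physical grounds that the lifetime of such a state is $e^{N\Lambda+o(N)}$, with $\Lambda$ a free energy barrier.

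For regular interactions this question goes back to Dawson and Gärtner [11]; see [15, 19, 1, 8] for later developments. Our starting point is the work of Monmarché [18]. For a quadratic interaction, he proved that exit times from a metastable domain are asymptotically exponential and exponentially large in $N$, and that chaos propagates almost up to these times. He left open the matching upper bound on the exit time, and the case of interactions which do not act through the barycenter. To our knowledge, no result on metastable lifetimes was available for (1) in the supercritical range.

**Our approach: localization away from collapse.** In [18], the energy is modified outside the metastable domain so as to obtain a uniform log-Sobolev inequality. We keep the idea of discarding part of the state space, but we restrict $m_N$ rather than modify it. Away from measures with an atom of mass at least $8\pi/\chi$, it satisfies large deviation bounds and a weak Poincaré inequality with sharp exponential rate. Near such measures, a monotonicity formula shows that the system explodes in bounded time. It remains to exclude other wells in which the system could be trapped on its way to collapse. We do this through an exact identity for the second variation of $\mathcal F$.

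**Main contributions and organization.** For every $\chi\in(8\pi,4\pi^2)$ we prove:

1. propagation of chaos, uniformly in time until the explosion (Theorem 2);
2. the Arrhenius law, with matching bounds, and the exponential limit law for the explosion time (Theorem 3);
3. the instability of all non-constant stationary states (Theorem 4).

Section 2 states these results and deduces Theorems 2 and 3 from the rest of the paper. Section 3 studies $m_N$, Section 4 the collapse region, Section 5 the free energy landscape and Section 6 the exit times. The appendices contain auxiliary results.

### General notations

$\mathcal P$ is the compact space of probability measures on $\mathbb T$, with the $L^1$ Wasserstein distance $\mathcal W$. We identify measures with their densities and write $\langle\mu,\varphi\rangle=\int\varphi\,d\mu$. For $\mathbf x\in\mathbb T^N$ and $A\subset\mathcal P$, we set $\mu_{\mathbf x}=\frac1N\sum_i\delta_{x_i}$ and $[A]=\{\mathbf x:\mu_{\mathbf x}\in A\}$. The quadratic form $\mathcal E$ is the squared $\dot H^{-1}$ seminorm, so $\mathcal E\ge0$ and $\mathcal F(\rho_*)=0$. A *polygonal path* is a finite concatenation of segments $s\mapsto(1-s)\mu+s\nu$ between measures of finite entropy.

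## 2 Main results

### 2.1 Settings

Let $\alpha=8\pi/\chi$, and let $\mathcal C\subset\mathcal P$ be the closed set of measures having an atom of mass at least $\alpha$. As in [7, 13] (see also [25]), $\mathbf X$ is defined as the diffusion on $E_N=[\mathcal P\setminus\mathcal C]$ associated with the closure in $L^2(m_N)$ of
$$\mathcal D(f)=\int|\nabla f|^2dm_N,\qquad f\in C_c^\infty(E_N).$$
Its lifetime $\zeta_N$ is the *explosion time*. We write $\mu^N_t=\mu_{\mathbf X_t}$. If $\zeta_N<\infty$, then $\mu_t^N$ has a limit in $\mathcal C$ as $t\uparrow\zeta_N$ (Appendix A), and we freeze it there. For an open set $D\subset\mathcal P$, let $\tau_D=\inf\{t:\mu_t^N\notin D\}$.

We use the following classical facts about (2); see [10] for the torus. A bounded initial density gives a unique maximal solution. It is locally bounded in time, continuous in $L^2$, smooth and positive for $t>0$, and it depends continuously on the data. It satisfies
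$$\frac d{dt}\mathcal F(\rho_t)=-\int\rho_t\,|\nabla(\ln\rho_t-\chi G*\rho_t)|^2. \tag{3}$$
Moreover,
$$\sup_tH(\rho_t)\le M\quad\Longrightarrow\quad\rho\text{ is global and }\sup_{t\ge1}\|\rho_t\|_{C^k}\le C(M,k)\text{ for all }k. \tag{4}$$
Indeed, $\frac d{dt}\|\rho\|_2^2\le-2\|\nabla\rho\|_2^2+\chi\|\rho\|_3^3$, and $\|\rho\|_3^3\le\varepsilon\|\rho\|_{H^1}^2\|\rho\ln\rho\|_1+C_\varepsilon$ by [3]. Nash's inequality then gives $\|\rho_t\|_2^2\le C(M)(1+1/t)$, and parabolic regularity gives (4).

**Assumption 1.**

- **(Coupling)** $8\pi<\chi<4\pi^2$.
- **(Initial distribution)** $\mathbf X_0\sim\rho_0^{\otimes N}$, where $\rho_0$ is a bounded density such that the solution of (2) is global and converges weakly to $\rho_*$.

This assumption is in force throughout. By Proposition 6 and (4), it implies $\mathcal F(\rho_t)\to0$.

**Example 1.** The second condition holds for $\rho_0=\rho_*$, and for every bounded density close enough to $\rho_*$ in $L^2$ [10].

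The *free energy barrier* is
$$\Lambda=\inf\Big\{\sup_{s\in[0,1)}\mathcal F(\gamma_s)\ :\ \gamma\in C([0,1],\mathcal P),\ \gamma_0=\rho_*,\ \gamma_1\in\mathcal C\Big\}.$$
The reference time scale, which does not depend on $\rho_0$, is
$$t_N=\inf\{t:\ \mathbb P_{\rho_*^{\otimes N}}(\zeta_N>t)\le e^{-1}\}.$$

### 2.2 Results

**Proposition 1.** *We have $0<\Lambda<\infty$, and (2) has a smooth stationary solution $\rho^\dagger\neq\rho_*$ with $\mathcal F(\rho^\dagger)=\Lambda$.*

The first theorem says that (2) describes the particles for as long as they exist.

**Theorem 2.** *Under Assumption 1, for every $\eta>0$,*
$$\sup_{t\ge0}\ \mathbb P\big(t<\zeta_N,\ \mathcal W(\mu^N_t,\rho_t)>\eta\big)\underset{N\to\infty}\longrightarrow0.$$

The second one, which is our main result, determines how long this is.

**Theorem 3.** *Under Assumption 1,*
$$\frac1N\ln t_N\underset{N\to\infty}\longrightarrow\Lambda\qquad\text{and}\qquad\sup_{s\ge0}\big|\mathbb P(\zeta_N>st_N)-e^{-s}\big|\underset{N\to\infty}\longrightarrow0.$$

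Both rely on the following rigidity property of the stationary equation.

**Theorem 4.** *Let $8\pi<\chi<4\pi^2$, and let $\rho$ be a smooth positive probability density with $-\Delta\ln\rho=\chi(\rho-1)$. Assume that $\rho$ is stable, meaning that $\int\xi^2/\rho\ge\chi\,\mathcal E(\xi)$ for all smooth $\xi$ of zero mean. Then $\rho=\rho_*$. Consequently, $\mathcal F$ has no local minimizer of finite entropy in $\mathcal P$ other than $\rho_*$.*

We add some remarks on the scope of these statements.

- At time $st_N$, the empirical measure is close to $\rho_*$ with probability $e^{-s}+o(1)$, and has collapsed with probability $1-e^{-s}+o(1)$. So $t=o(t_N)$ is exactly the range of validity of the mean-field approximation.
- The interval $(8\pi,4\pi^2)$ is, up to its endpoints, the whole metastable range. Below it $\mathcal C$ is empty, and above it $\rho_*$ is unstable [10].
- For $\chi\le8\pi$, $\rho_*$ is the only stationary state [17]. In our range, non-constant ones exist by Struwe and Tarantello [22], whose mountain pass theorem is the model for Proposition 1. Theorem 4 shows that all of them are unstable.

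### 2.3 Proofs of the main results

We prove Theorems 2 and 3 from the results of the later sections. Proposition 1 and Theorem 4 are proven in Section 5.

By Proposition 11, for every $\varepsilon>0$ and every large enough $T$ there are events $\mathcal A_N$, determined at time $T$, such that
$$\mathbb P(\mathcal A_N)\to1,\qquad\mathbb P(\mathcal A_N,\ t<\zeta_N,\ \mathbf X_t\in\cdot\,)\le e^{\varepsilon N}m_N\quad\text{for all }t\ge T. \tag{5}$$
For $h\in(0,\Lambda)$, Proposition 10 provides an open set $U_h\ni\rho_*$ with $\overline U_h\cap\mathcal C=\emptyset$, such that $\mathcal F>h$ on $\partial U_h$ and $\mathcal F>0$ on $\overline U_h\setminus\{\rho_*\}$. By Proposition 12, for $N$ large and all $s\ge0$,
$$\int\mathbb P_{\mathbf x}(\mu^N\text{ visits }\partial U_h\text{ during }[0,s])\,m_N(d\mathbf x)\le(s+1)e^{-Nh}. \tag{6}$$
We set $U=U_{3\Lambda/4}$ and $s_N=e^{N\Lambda/2}$.

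*Proof of Theorem 2.* Proposition 16 covers bounded time intervals. It thus suffices to show that, for every open neighborhood $V\subset U$ of $\rho_*$ and $T$ large enough,
$$\sup_{t\ge T}\mathbb P(t<\zeta_N,\ \mu_t^N\notin V)\to0. \tag{7}$$
Let $c=\min_{\overline U\setminus V}\mathcal F$, which is positive by lower semicontinuity. Take $\varepsilon<\min(c,\Lambda/4)$, and $T$ such that (5) holds and $\rho_T\in U$. For $t\ge T$, let $J=[\max(T,t-s_N),t]$.

On $\{t<\zeta_N\}$, up to an event of probability $o(1)$ uniformly in $t$, $\mu^N$ visits $U$ during $J$. This follows from Proposition 16 if $T\in J$, and from Proposition 14 otherwise. By (5) and (6), the probability that $\mathcal A_N$ holds and $\mu^N$ visits $\partial U$ during $J$ is at most $2e^{N(\varepsilon-\Lambda/4)}$. Outside these events, $\mu_t^N\in U$. Finally, (5) and Proposition 6 give
$$\mathbb P(\mathcal A_N,\ \mu^N_t\in U\setminus V)\le e^{N(\varepsilon-c)+o(N)}.\qquad\square$$

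*Proof of Theorem 3.* **Step 1: the exponent.** Let $\varepsilon\in(0,\Lambda/3)$, and take $T$ such that (5) holds and $\rho_T\in U_{\Lambda-\varepsilon}$. With probability $1-o(1)$, $\mu_T^N\in U_{\Lambda-\varepsilon}$, and the system must then cross $\partial U_{\Lambda-\varepsilon}$ before exploding. Hence
$$\mathbb P(\zeta_N\le e^{N(\Lambda-3\varepsilon)})\le o(1)+2e^{\varepsilon N}e^{N(\Lambda-3\varepsilon)}e^{-N(\Lambda-\varepsilon)}\to0.$$
Proposition 14 gives $\mathbb P(\zeta_N>e^{N(\Lambda+\varepsilon)})\to0$. Taking $\rho_0=\rho_*$ shows that $\frac1N\ln t_N\to\Lambda$.

**Step 2: loss of memory.** Let $g_r(\mathbf x)=\mathbb P_{\mathbf x}(\zeta_N>r)$. We claim that there are a neighborhood $V\subset U$ of $\rho_*$ and numbers $\kappa_N(r)\in[0,1]$ such that, for $N$ large and all $r\ge0$,
$$\int_{[V]}(g_r-\kappa_N(r))^2dm_N\le e^{-N\Lambda/5}. \tag{8}$$
By (6), $\int_{[U]}\mathbb P_{\mathbf x}(\tau_U\le s_N)\,dm_N\le2e^{-N\Lambda/4}$. For $r<s_N$, this gives (8) with $\kappa_N(r)=1$.

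For $r\ge s_N$, set $f(\mathbf x)=\mathbb E_{\mathbf x}[g_{r-s_N}(\mathbf X_{s_N});\,s_N<\tau_U]$. Then $0\le g_r-f\le\mathbb P_\cdot(\tau_U\le s_N)$ on $[U]$. The function $f$ is symmetric in the particles. The spectral theorem for the process killed outside $[U]$, followed by Proposition 6, gives
$$\mathcal D(f)\le m_N[U]/s_N\le e^{-N\Lambda/2+o(N)}.$$
Proposition 13, applied to the constant path at $\rho_*$, provides $V$ and $\kappa_N(r)$ with $\int_{[V]}(f-\kappa_N(r))^2dm_N\le e^{-N\Lambda/3}$. This proves (8).

**Step 3: the limit law.** We conclude as in the pathwise approach to metastability [6]. Let $S_N(t)=\mathbb P(\zeta_N>t)$, and take $T$ such that (7) holds and (5) holds with $\varepsilon<\Lambda/5$. The Markov property and (8) give, uniformly in $t\ge T$ and $r\ge0$,
$$S_N(t+r)=\kappa_N(r)S_N(t)+o(1).$$
Since $S_N(T)\to1$, we obtain, uniformly in $r,r'\ge0$,
$$\kappa_N(r)=S_N(T+r)+o(1),\qquad\kappa_N(r+r')=\kappa_N(r)\kappa_N(r')+o(1).$$
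The function $S_N$ is continuous, because the semigroup is strongly continuous on $L^1(m_N)$. The first relation for $\rho_0=\rho_*$, with its own time $T_*$, therefore gives $\kappa_N(t_N-T_*)\to e^{-1}$. The second one gives $\kappa_N(q(t_N-T_*))\to e^{-q}$ for rational $q>0$.

As $\kappa_N$ does not depend on $\rho_0$, we get $S_N(T+q(t_N-T_*))\to e^{-q}$ for every admissible $\rho_0$. Since $S_N$ is monotone and $t_N\to\infty$, the theorem follows. $\square$

## 3 The Gibbs measure away from collapse

Let $\mathcal P(a,r)$ be the set of measures giving mass at most $a$ to every closed ball of radius $r$. If all atoms of all measures in a compact set $K$ have mass less than $a$, then by compactness $\mathcal P(a,r)$ is a neighborhood of $K$ for small $r$. If $K\cap\mathcal C=\emptyset$, this applies with some $a<\alpha$.

For $L\ge0$, set $R_L=(G-L)_+$ and $Y_L(\mathbf x)=\frac\chi N\sum_{i<j}R_L(x_i-x_j)$. Then
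$$\ln w_N(\mathbf x)\le\frac{\chi N}2\langle\mu_{\mathbf x}\otimes\mu_{\mathbf x},G\wedge L\rangle+Y_L(\mathbf x). \tag{9}$$
The next lemma is a local version of the partition function bound of [5].

**Lemma 5.** *Let $p\ge1$ and $a,r,\varepsilon>0$ with $pa<\alpha$. For $L$ large enough and all $N$,*
$$\int_{[\mathcal P(a,r)]}e^{pY_L}d\mathbf x\le e^{\varepsilon N}.$$

*Proof.* Take $p'>p$ with $p'a<\alpha$, so that $\lambda:=p'\chi a/2<4\pi$. Consider a uniformly shifted grid of squares of side $\ell<r$. The support of $R_L$ shrinks to $0$. So for $L$ large, two points whose difference is in this support share a cell with probability at least $p/p'$. By Jensen's inequality, it suffices to treat a fixed grid, with $p'$ in place of $p$, keeping only the pairs lying in a common cell.

Condition on the cell of each particle. We may assume that each cell holds at most $aN$ of them. By convexity, a cell with $k$ particles contributes a factor at most
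$$\frac1k\sum_i\prod_{j\ne i}e^{\lambda R_L(x_i-x_j)}.$$
These factors are conditionally independent, with expectation at most $\big(1+\ell^{-2}\int(e^{\lambda R_L}-1)\big)^k$. Since $e^{\lambda G}$ is integrable, the last integral vanishes as $L\to\infty$. $\square$

**Proposition 6.** *Let $K\subset\mathcal P\setminus\mathcal C$ be compact.*

1. *$\mathcal F$ is lower semicontinuous on $\mathcal P\setminus\mathcal C$, and $\mathcal F\ge cH-C$ on $K$ for some $c,C>0$.*
2. *$\limsup\frac1N\ln m_N[K]\le-\min_K\mathcal F$.*
3. *For each $h$, $\mathcal E(\mu-\nu)\to0$ as $\mathcal W(\mu,\nu)\to0$, uniformly over $\mu,\nu\in K\cap\{\mathcal F\le h\}$.*

*Proof.* Let $j(\mu)=\inf_V\limsup\frac1N\ln m_N[V]$, where $V$ ranges over open neighborhoods of $\mu$. This function is upper semicontinuous. If $H(\mu)<\infty$, the law of large numbers for U-statistics gives
$$\frac1N\ln\frac{\mu^{\otimes N}}{w_N}\to\mathcal F(\mu)\quad\text{in }\mu^{\otimes N}\text{-probability}. \tag{10}$$
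Hence $j\ge-\mathcal F$.

Conversely, let $\mu\notin\mathcal C$. Take $p>1$ and $a,r$ such that $pa<\alpha$ and $\mathcal P(a,r)$ is a neighborhood of $\mu$. By (9), Hölder's inequality, Lemma 5 and Sanov's theorem, for $L\ge L(p,a,r,\varepsilon)$,
$$j(\mu)\le\frac\chi2\langle\mu\otimes\mu,G\wedge L\rangle-\Big(1-\frac1p\Big)H(\mu)+\varepsilon.$$
If $H(\mu)=\infty$, then $j(\mu)=-\infty$. Otherwise $\mu$ has no atom and $p$ can be taken arbitrarily large. In both cases $j(\mu)=-\mathcal F(\mu)$. This proves the semicontinuity and, by a finite covering, the second point. One choice of $(p,a,r)$ works on all of $K$, so the display also gives $\mathcal F\ge cH-C$.

For the third point, let $R_L$ be supported in $B(0,r_L)$, with $r_L\to0$. The inequality $st\le s\ln_+s+e^t$ gives
$$\langle\mu\otimes\mu,R_L\rangle\le(H(\mu)+1)\sup_y\mu(B(y,r_L))+\int_{B(0,r_L)}e^{R_L}.$$
By uniform integrability, this vanishes as $L\to\infty$, uniformly when $H$ is bounded. We conclude using the continuity of $G\wedge L$ and
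$$\mathcal E(\mu-\nu)\le\langle(\mu-\nu)^{\otimes2},G\wedge L\rangle+\langle\mu\otimes\mu+\nu\otimes\nu,R_L\rangle.\qquad\square$$

## 4 The collapse region

For $\varphi\in C^2(\mathbb T)$ and $x\ne y$, let $K_\varphi(x,y)=\nabla G(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))$. On the diagonal, set $K_\varphi(x,x)=-\frac1{2\pi}\lambda_{\max}(\nabla^2\varphi(x))$. This kernel is lower semicontinuous and bounded by $C\|\nabla^2\varphi\|_\infty$. The same is therefore true, as a function of $\mu$, of
$$Q(\mu,\varphi)=\langle\mu,\Delta\varphi\rangle+\frac\chi2\langle\mu\otimes\mu,K_\varphi\rangle.$$
We call a continuous path in $\mathcal P$ a *generalized solution* if
$$\langle\mu_t-\mu_s,\varphi\rangle\ge\int_s^tQ(\mu_r,\varphi)\,dr\qquad\text{for all }s\le t,\ \varphi\in C^2(\mathbb T). \tag{11}$$
This is a variant of Poupaud's solutions with defect measure [20]. Bounded solutions of (2) satisfy (11) with equality.

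Applying (11) to $\pm\varphi$ shows that $t\mapsto\langle\mu_t,\varphi\rangle$ is $C\|\nabla^2\varphi\|_\infty$-Lipschitz. By semicontinuity, its lower right Dini derivative satisfies $D_+\langle\mu_t,\varphi\rangle\ge Q(\mu_t,\varphi)$ at every $t$.

**Proposition 7.** *There is $r_0>0$ such that $\mathcal O=\{\mathcal W(\cdot,\mathcal C)<r_0\}$ has the following properties.*

1. *No generalized solution on $[0,1]$ starts in $\overline{\mathcal O}$.*
2. *For $N$ large, $\mathbb P_{\mathbf x}(\zeta_N\le2)\ge1/2$ whenever $\mu_{\mathbf x}\in\overline{\mathcal O}$.*

*Proof.* By the Arzelà–Ascoli theorem and Fatou's lemma, the generalized solutions on $[0,1]$ form a compact set. So do their initial values, and this last set is disjoint from $\mathcal C$ by Lemma 8 below. This proves the first point. If the second failed along a subsequence, Lemma 15 would produce a generalized solution on $[0,1]$ starting in $\overline{\mathcal O}$. $\square$

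**Lemma 8.** *No generalized solution on $[0,1]$ starts in $\mathcal C$.*

Step 1 below is the classical local second moment argument [23]. The difficulty is an atom of exactly critical mass. We treat it by a maximum principle inspired by the local moments of [2] and the monotonicity formulas of [26].

*Proof.* Suppose that $\mu_0\in\mathcal C$, and set $\sigma_t=\mu_t/\alpha$. Its total mass lies in $(1,2)$.

Let $\Phi\in C^2(\mathbb R^2)$ vanish outside the unit ball, let $b\in\mathbb T$, $R\le1/4$ and $\varphi=\Phi((\cdot-b)/R)$. Identify $\mathbb T$ with the unit square centered at $b$, and let $\tilde\sigma$ be the image of $\sigma_t$ under $x\mapsto(x-b)/R$. Since $\chi\alpha=8\pi$ and $G+\frac1{2\pi}\ln|\cdot|$ is smooth and even on $(-1,1)^2$,
$$\frac{R^2}\alpha Q(\mu_t,\varphi)=\langle\tilde\sigma,\Delta\Phi+B\cdot\nabla\Phi\rangle-2\iint\frac{(x-y)\cdot(\nabla\Phi(x)-\nabla\Phi(y))}{|x-y|^2}\,\tilde\sigma(dx)\tilde\sigma(dy). \tag{12}$$
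Here the vector field $B$ satisfies $|B|\le CR$ and $|\nabla B|\le CR^2$ on the unit ball. The kernel equals $\lambda_{\max}(\nabla^2\Phi)$ on the diagonal, is bounded, and vanishes at infinity.

**Step 1: atoms of $\sigma_{t_0}$ have mass at most $1$ if $t_0<1$, and at least $1$ if $t_0>0$.** Let $m=\sigma_{t_0}(\{b\})>0$, and let $\tilde\sigma_s$ be the rescaled measure at time $t_0+R^2s$. By the Lipschitz bound, $\tilde\sigma_s\to m\delta_0$ vaguely as $(R,s)\to0$. Take $\Phi\ge0$ equal to $|x|^2$ near $0$. Applying (12) to $\pm\Phi$ gives, as $(R,s)\to0$,
$$0\le\langle\tilde\sigma_s,\Phi\rangle=\langle\tilde\sigma_0,\Phi\rangle+s\,\big(4m(1-m)+o(1)\big).$$
Since $\langle\tilde\sigma_0,\Phi\rangle\to0$ as $R\to0$, a small $s>0$ forces $m\le1$ and a small $s<0$ forces $m\ge1$.

From now on we take $\Phi=\omega^3$, where $\omega=(1-|x|^2)_+$. Set
$$Z(x)=x\,\omega(x)^2,\qquad k(x,y)=\frac{(x-y)\cdot(Z(x)-Z(y))}{|x-y|^2},$$
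with $k$ extended to the diagonal by its lower limit. Then (12) reads
$$\frac{R^2}\alpha Q(\mu_t,\varphi)=\langle\tilde\sigma,24|x|^2\omega-12\omega^2-6B\cdot Z\rangle+12\langle\tilde\sigma\otimes\tilde\sigma,k\rangle. \tag{13}$$

**Step 2: $\sigma_{t_0}$ has full support for $t_0\in(0,1)$.** Let $a$ be a point of its support which is not an atom. We have
$$24|x|^2\omega-12\omega^2=24\omega-36\omega^2,\qquad|k(x,y)|\le C\Big(\frac{\omega(x)}{1+|y|}+\frac{\omega(y)}{1+|x|}\Big).$$
Moreover $\langle\tilde\sigma,(1+|\cdot|)^{-1}\rangle\to0$ as $(t,b,R)\to(t_0,a,0)$. So there is $\delta>0$ such that (13) is at least $\langle\tilde\sigma,23\omega-36\omega^2\rangle$ when $|t-t_0|$, $|b-a|$ and $R$ are at most $\delta$.

Fix $R\le\delta$ and let $b$ move at constant speed in $B(a,\delta)$. This adds a term bounded by $C'\omega^2$ to the integrand, and $23\omega-(36+C')\omega^2\ge-C''\omega^3$. By Grönwall's lemma, $\langle\tilde\sigma,\omega^3\rangle$ remains positive if it is positive initially.

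At some time $t<t_0$ close to $t_0$, the support of $\sigma_t$ meets $B(a,\delta)$. Start $b$ at such a point, and let it end at any point of $B(a,\delta)$ at time $t_0$. As $R$ is arbitrarily small, $B(a,\delta)\subset\operatorname{supp}\sigma_{t_0}$.

By Step 1, $\sigma_{t_0}$ has at most one atom and is not purely atomic. The complement of this atom is connected, so the claim follows.

**Step 3: a monotonicity formula.** Suppose that $\sigma_{t_0}(\{a\})=1$ with $t_0<1$, and let $\eta>0$ be small. There are small $r,\delta>0$ such that, for $t\in[t_0,t_0+\delta]$,
$$\sigma_t(|x-a|\le3r)\le1+\eta,\qquad\sigma_t(r\le|x-a|\le3r)\le\eta.$$
For $R_0\le\eta r$ and $\theta\in\{0,4\}$, set $R(t)^2=R_0^2-\theta(t-t_0)$ and
$$M(t)=\max_{|b-a|\le2r}\big\langle\sigma_t,\Phi((\cdot-b)/R(t))\big\rangle-1\le\eta.$$
We claim that
$$M(t)\ge-\eta\quad\Longrightarrow\quad D_+M(t)\ge12M(t)/R(t)^2. \tag{14}$$

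If $M(t)\ge-\eta$, a maximizer $b$ is an interior point, so $\langle\tilde\sigma,Z\rangle=0$. Let
$$A=\langle\tilde\sigma,\omega^2\rangle\ge1+M,\qquad S=\langle\tilde\sigma,|x|^2\omega\rangle,\qquad c(y)=\min(|y|,1/|y|).$$
Then $|\langle\tilde\sigma,B\cdot Z\rangle|\le CR^2S$, and Lemma 17 gives $\langle\tilde\sigma\otimes\tilde\sigma,k\rangle\ge A^2-CS\langle\tilde\sigma,c\rangle$.

Since $c^2\le1-\omega^3$, the mass in $B(a,3r)$ contributes at most $\sqrt{2\eta(1+\eta)}$ to $\langle\tilde\sigma,c\rangle$. The remaining mass contributes at most $2R/r\le2\eta$. For $\eta$ small, (13) is therefore at least
$$12A(A-1)+12S\ge12M+12S.$$
The variation of $R(t)$ contributes $-3\theta\langle\tilde\sigma,|x|^2\omega^2\rangle\ge-12S$ to $R^2D_+M$. This proves (14).

**Step 4: conclusion.** By Step 1, $\sigma_0$ has an atom of mass $1$. Apply (14) with $t_0=0$ and $\theta=0$. It gives $M\ge0$ on $[0,\delta]$ for all small $R_0$. Letting $R_0\to0$, we find that $\sigma_{t_1}$ has an atom, of mass $1$, at some $t_1\in(0,1)$.

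Now apply (14) with $t_0=t_1$, $\theta=4$ and $R_0^2<4\delta$. By Step 2, $M(t_1)>0$. Hence $M(t)\ge M(t_1)(R_0/R(t))^6$, which diverges as $R(t)\to0$. This contradicts $M\le\eta$. $\square$

## 5 The free energy landscape

### 5.1 Instability of non-constant stationary states

*Proof of Theorem 4.* Rescale the torus to $(\mathbb R/2\pi\mathbb Z)^2$, with normalized integrals. Set $\beta=\chi/4\pi^2\in(2/\pi,1)$ and $u=\ln\rho$, so that $-\Delta u=\beta(\rho-1)$. Stability, applied to $\xi=\Delta\phi$, gives
$$\int\frac{|\Delta\phi|^2}\rho\ge\beta\int|\nabla\phi|^2\qquad\text{for all smooth complex }\phi. \tag{15}$$
Identify $\mathbb Z^2$ with $\mathbb Z[i]$. Sums below run over $n\ne0$. Let $a_n=|\hat u_n|^2=\beta^2|\hat\rho_n|^2/|n|^4$ and $z=\partial_1u+i\partial_2u$, and set
$$P+iI=\int z^2=\sum n^2a_n,\qquad D=\sum(|n|^2-\beta)a_n.$$
Using the symmetries of the square, we may assume that $P,I\ge0$.

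**Step 1: an identity.** Take $\phi=e^{u/2+ik\cdot x}$ with $k\in\mathbb Z^2$. Then
$$\frac{|\Delta\phi|^2}\rho=\Big(\frac{\Delta u}2+\frac{|\nabla u|^2}4-|k|^2\Big)^2+(k\cdot\nabla u)^2,\qquad|\nabla\phi|^2=\rho\Big(\frac{|\nabla u|^2}4+|k|^2\Big).$$
Since $\beta\rho\nabla u=-\nabla\Delta u$, we have $\beta\int\rho|\nabla u|^2=\int(\Delta u)^2$. So the difference of the two sides of (15) is
$$\frac14\int\Delta u\,|\nabla u|^2+\frac1{16}\int|\nabla u|^4+\frac12\operatorname{Re}\big(\bar k^2(P+iI)\big)+|k|^4-\beta|k|^2.$$
The first integral equals $\beta\int|\nabla u|^2-\int(\Delta u)^2=\sum(\beta|n|^2-|n|^4)a_n$. For the second, the equation gives
$$(\partial_1-i\partial_2)z^2=2z\Delta u=2(\partial_1+i\partial_2)(\beta u+\Delta u).$$
The $n$-th Fourier coefficient of $z^2$ thus has modulus $2(|n|^2-\beta)|\hat u_n|$. By Parseval's identity,
$$\int|\nabla u|^4=P^2+I^2+4\sum(|n|^2-\beta)^2a_n.$$
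Altogether, (15) becomes $|P+iI+4k^2|^2\ge16\beta|k|^2+4\beta D$. For $k=0$ and $k=i$ this reads
$$P^2+I^2\ge4\beta D,\qquad(P-4)^2+I^2\ge16\beta+4\beta D. \tag{16}$$

**Step 2: bounds on $P$ and $I$.** Lemma 18 gives $I\le\pi\beta^2$. Now apply it to the density $\rho(x_1+x_2,x_1-x_2)$, whose Fourier coefficients are the $\hat\rho_n$, placed at $(n_1+n_2,n_1-n_2)$. This gives $P\le2\pi\beta^2$.

Let $M=\sum(|n|^2-1)a_n$. Since $P\le\sum|n|^2a_n$,
$$D\ge(1-\beta)P+\beta M.$$
We have $|n|^2-1\ge n_1n_2$ and $|n|^2-1\ge2n_1n_2-\mathbf 1_{n_1=n_2}$. Also $\sum_{n_1=n_2}a_n\le\beta^2\pi^4/180<0.55\beta^2$. With $s=I/\beta^2\in[0,\pi]$, it follows that
$$M/\beta^2\ge\max(s/2,\ s-0.55).$$
This is strictly larger than $s^2/4$ on $(0,\pi]$: use the first term for $s<2$, and the second for $s\ge2$, where $(s-2)^2<1.8$. Hence
$$4\beta D\ge4\beta(1-\beta)P+I^2,\qquad\text{with strict inequality if }I>0. \tag{17}$$

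**Step 3: conclusion.** Suppose that $P>0$. By (16) and (17),
$$P\ge4\beta(1-\beta)\qquad\text{and}\qquad|P-4|\ge4\sqrt\beta.$$
As $P\le2\pi\beta^2<4(1+\sqrt\beta)$, the second inequality forces $P\le4(1-\sqrt\beta)$. With the first, this gives $\beta(1+\sqrt\beta)\le1$. But $\beta(1+\sqrt\beta)>1.14$ for $\beta>2/\pi$.

Hence $P=0$. Then (16) and (17) give $I=0$ and $D=0$, so $u$ is constant.

Finally, return to $\mathbb T$ and let $\mu$ be a local minimizer of finite entropy. Then $v=\chi G*\mu\in H^1$, so $\nu=e^v/\int e^v$ is in every $L^p$, $p<\infty$, by the Moser–Trudinger inequality. The convexity of $H$ and of $\mathcal E$ gives
$$\mathcal F((1-s)\mu+s\nu)\le\mathcal F(\mu)-s\int\mu\ln\frac\mu\nu.$$
Therefore $\mu=\nu$, and by elliptic regularity $\mu$ is a smooth positive solution. Its second variation is non-negative, so $\mu=\rho_*$. $\square$

### 5.2 The well and its barrier

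**Lemma 9.** *If $\mu\in\mathcal O$ has finite entropy and $\varepsilon>0$, there is a continuous path from $\mu$ to $\mathcal C$ along which $\mathcal F\le\mathcal F(\mu)+\varepsilon$, except at its endpoint. In particular $\Lambda<\infty$.*

*Proof.* First follow the heat flow for a short time. Along it $H$ decreases and $\mathcal E$ is continuous, and we reach a smooth density in $\mathcal O$. Then follow (2), along which $\mathcal F$ decreases. By Proposition 7, the maximal time is finite, and by the Lipschitz bound the solution has a weak limit at that time. If this limit were not in $\mathcal C$, the entropy would be bounded by Proposition 6, contradicting (4).

For the last claim, note that $\mathcal F$ is bounded on the segment from $\rho_*$ to a smooth density in $\mathcal O$. $\square$

**Proposition 10.**

1. *For $h\in(0,\Lambda)$, there is an open set $U_h\ni\rho_*$ with $\overline U_h\cap\mathcal C=\emptyset$, such that $\mathcal F>h$ on $\partial U_h$ and $\mathcal F>0$ on $\overline U_h\setminus\{\rho_*\}$.*
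2. *Let $H(\mu)<\infty$ and $\varepsilon>0$. There is a polygonal path from $\mu$ to $\mathcal O\cup\{\rho_*\}$ along which $\mathcal F\le\mathcal F(\mu)+\varepsilon$, and one from $\mu$ to $\mathcal O$ along which $\mathcal F\le\mathcal F(\mu)+\Lambda+\varepsilon$.*

*Proof.* Let $\mu\notin\mathcal O$, $h\ge\mathcal F(\mu)$ and $\varepsilon>0$. Set $K=\{\mathcal W(\cdot,\mathcal C)\ge r_0/2\}$ and $\Sigma=K\cap\{\mathcal F\le h\}$, which is compact. Let $\Sigma_0$ be the set of points of $\Sigma$ joined to $\mu$ by a polygonal path with $\mathcal F\le h+\varepsilon$.

On the segment between $\nu,\nu'\in\Sigma$, we have $\mathcal F\le h+\frac\chi8\mathcal E(\nu-\nu')$. By Proposition 6, $\Sigma_0$ is thus at positive distance from $\Sigma\setminus\Sigma_0$. One of the following holds.

- (a) $\Sigma_0$ meets $\mathcal O$.
- (b) A small open neighborhood $U$ of $\Sigma_0$ satisfies $\overline U\subset K$ and $\mathcal F>h$ on $\overline U\setminus\Sigma_0$.

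In case (b), any minimizer of $\mathcal F$ on $\overline U$ is a local minimizer. By Theorem 4, $\rho_*\in\Sigma_0$ and $\mathcal F>0$ on $\overline U\setminus\{\rho_*\}$. In particular $\mathcal F(\mu)\ge0$.

We use this alternative three times. Note that $\rho_*\notin\mathcal O$ by Proposition 7.

- For $\mu=\rho_*$ and $h+2\varepsilon<\Lambda$, Lemma 9 excludes (a). This proves the first point.
- For $\mu=\rho_*$ and $h=\Lambda+\varepsilon$, case (b) is excluded, since every path from $\rho_*$ to $\mathcal C$ would cross $\partial U$. So $\rho_*$ is joined to $\mathcal O$ by a polygonal path with $\mathcal F\le\Lambda+2\varepsilon$.
- For general $\mu\notin\mathcal O$ and $h=\mathcal F(\mu)$, we get the first path of the second point. In case (b) we extend it by the path just found, and use $\mathcal F(\mu)\ge0$. $\square$

*Proof of Proposition 1.* Let $H(\mu)<\infty$ and $v=\chi G*\mu$, so that $\|\nabla v\|_2^2=\chi^2\mathcal E(\mu)$. We have $H(\mu)\ge\langle\mu,v\rangle-\ln\int e^v$. If $\|\nabla v\|_2\le1$, the Poincaré and Moser–Trudinger inequalities give $\int e^v\le1+\frac1{8\pi^2}\|\nabla v\|_2^2+C\|\nabla v\|_2^3$. Hence, as in [22],
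$$\mathcal F(\mu)\ge\frac\chi2\Big(1-\frac\chi{4\pi^2}\Big)\mathcal E(\mu)-C\mathcal E(\mu)^{3/2}.$$
By Proposition 6, $\mathcal E(\mu)$ is small when $\mathcal F(\mu)\le0$ and $\mu$ is near $\rho_*$. So $\mathcal F>0$ on a punctured ball around $\rho_*$. Its minimum on a small sphere is positive, and therefore $\Lambda>0$.

Let $\varepsilon$ be small and $h=\Lambda-\varepsilon$. Convolve the path of Proposition 10 with a heat kernel at a small time. This gives a polygonal path $(\gamma_s)_{s\in[0,1]}$ of smooth densities from $\rho_*$ to $\mathcal O$, with $\mathcal F\le\Lambda+2\varepsilon$.

Let $J_0$ be the set of $s$ such that the solution of (2) from $\gamma_s$ enters $U_h\cap\{\mathcal F<h\}$. Let $J_1$ be the set of $s$ such that it enters $\mathcal O\cup(\{\mathcal F<h\}\setminus\overline U_h)$. These sets are open, with $0\in J_0$ and $1\in J_1$. They are disjoint: a solution cannot cross $\partial U_h$ once $\mathcal F<h$, and a solution trapped in $U_h$ is global by (4), so it never meets $\mathcal O$.

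Some $s$ thus belongs to neither set. The corresponding solution avoids $\mathcal O$ and satisfies $\Lambda-\varepsilon\le\mathcal F\le\Lambda+2\varepsilon$. By Proposition 6 and (4), it is bounded in every $C^k$ for $t\ge1$, uniformly in $\varepsilon$. At some time in $[1,2]$, its dissipation (3) is at most $3\varepsilon$. As $\varepsilon\to0$, a subsequence of these densities converges to a smooth $\rho^\dagger$ with $\nabla\rho^\dagger=\chi\rho^\dagger\nabla G*\rho^\dagger$ and $\mathcal F(\rho^\dagger)=\Lambda$. $\square$

## 6 Exit time estimates

Let $(P_t)$ be the semigroup of $\mathbf X$. By symmetry, $m_NP_t\le m_N$. Since $\rho_0$ is bounded and $G$ is bounded below,
$$\mathbb P(t<\zeta_N,\ \mathbf X_t\in\cdot\,)\le e^{CN}m_N\qquad\text{for all }t\ge0. \tag{18}$$

### 6.1 Lower bounds

We first improve (18). The argument rests on the fact, central in [11], that running the gradient flow backwards costs the gain in free energy.

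**Proposition 11.** *For $T,\varepsilon>0$, there are events $\mathcal A_N$, determined at time $T$, such that $\mathbb P(\mathcal A_N)\to1$ and, for $N$ large and all $t\ge T$,*
$$\mathbb P(\mathcal A_N,\ t<\zeta_N,\ \mathbf X_t\in\cdot\,)\le e^{N(\mathcal F(\rho_T)+\varepsilon)}m_N.$$

*Proof.* It suffices to treat $t=T$, and we may replace $\varepsilon$ by $3\varepsilon$. For $\eta>0$, let $\mathcal A_N$ be the event that
$$T<\zeta_N,\qquad\sup_{t\le T}\mathcal W(\mu^N_t,\rho_t)\le\eta,\qquad\frac{\rho_0^{\otimes N}}{w_N}(\mathbf X_0)\le e^{N(\mathcal F(\rho_0)+\varepsilon)}.$$
Its probability tends to $1$ by (10) and Proposition 16. The process started from $m_N$ and restricted to $\{T<\zeta_N\}$ is invariant under time reversal. Therefore
$$\mathbb P(\mathcal A_N,\ \mathbf X_T\in B)\le e^{N(\mathcal F(\rho_0)+\varepsilon)}\int_B\mathbb P_{\mathbf x}(\mathcal R)\,m_N(d\mathbf x),$$
where $\mathcal R=\{T<\zeta_N,\ \sup_{t\le T}\mathcal W(\mu_t^N,\rho_{T-t})\le\eta\}$.

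Choose $\delta\in(0,T)$ with $\mathcal F(\rho_\delta)\ge\mathcal F(\rho_0)-\varepsilon$. Set $T'=T-\delta$ and $\psi_t=\ln\rho_{T-t}-\chi G*\rho_{T-t}$, which is smooth for $t\le T'$. By (22), the exponential martingale associated with $NM^\psi$ equals $e^{N\Gamma(\mu^N)+O(1)}$ at time $T'$ on $\mathcal R$, where
$$\Gamma(\mu)=\langle\mu_{T'},\psi_{T'}\rangle-\langle\mu_0,\psi_0\rangle-\int_0^{T'}\Big(\langle\mu_t,\partial_t\psi_t+|\nabla\psi_t|^2\rangle+Q(\mu_t,\psi_t)\Big)dt.$$
For $\mu_t=\rho_{T-t}$ we have $\langle\partial_t\mu_t,\psi_t\rangle=-Q(\mu_t,\psi_t)=\langle\mu_t,|\nabla\psi_t|^2\rangle$. By (3), $\Gamma$ thus equals $\mathcal F(\rho_\delta)-\mathcal F(\rho_T)$ on this path. It is continuous there, because $\rho_t\otimes\rho_t$ does not charge the diagonal. For $\eta$ small and $N$ large, Markov's inequality gives $\mathbb P_{\mathbf x}(\mathcal R)\le e^{-N(\mathcal F(\rho_0)-\mathcal F(\rho_T)-2\varepsilon)}$. $\square$

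**Proposition 12.** *Let $\Sigma\subset\mathcal P\setminus\mathcal C$ be compact, with $\mathcal F>h$ on $\Sigma$. For $N$ large and all $s\ge0$,*
$$\int\mathbb P_{\mathbf x}(\mu^N\text{ visits }\Sigma\text{ during }[0,s])\,m_N(d\mathbf x)\le(s+1)e^{-Nh}.$$

*Proof.* Take a compact neighborhood $K$ of $\Sigma$, disjoint from $\mathcal C$, with $\min_K\mathcal F>h$. By the tightness in Lemma 15, there is $\delta\in(0,1)$, independent of $N$, such that from any point of $[\Sigma]$ the process stays in $[K]$ for a time $\delta$ with probability at least $1/2$. By the strong Markov property, the integral is at most
$$\frac2\delta\int_0^{s+1}(m_NP_t)[K]\,dt\le\frac2\delta(s+1)\,m_N[K].$$
We conclude with Proposition 6. $\square$

### 6.2 Upper bounds

The next statement is a weak Poincaré inequality in the sense of Röckner and Wang [21]. Its proof adapts the path method of Holley, Kusuoka and Stroock [16].

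**Proposition 13.** *Let $\mu$ and $\nu$ be joined by a polygonal path along which $\mathcal F\le\mathcal F(\mu)+h$. Let $V'$ be a neighborhood of $\nu$ and $\varepsilon,A>0$. There is a neighborhood $V$ of $\mu$ such that, for $N$ large, every symmetric $f$ in the domain of $\mathcal D$ with $0\le f\le1$ satisfies*
$$\int_{[V]}(f-\kappa)^2dm_N\le e^{N(h+\varepsilon)}\mathcal D(f)+e^{-AN},$$
*where $\kappa$ is the Lebesgue average of $f$ over a subset of $[V']$.*

*Proof.* **Step 1: discretization.** Cut $\mathbb T$ into squares of side $\ell$. For $\gamma\in\mathcal P$, let $\gamma^\ell$ be the piecewise constant density with the same cell masses. Let $G_\ell(x,y)$ be the infimum of $G(x'-y')$ over $x',y'$ in the cells of $x,y$. Then
$$\mathcal F_\ell(\gamma)=H(\gamma^\ell)-\frac\chi2\langle\gamma\otimes\gamma,G_\ell\rangle$$
is a continuous function of the cell masses. We fix $\ell$ so small that:

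- $\mathcal F_\ell\le\mathcal F(\mu)+h+\varepsilon$ on the path, by Jensen's inequality and dominated convergence for each pair of vertices;
- $H(\mu^\ell)\ge H(\mu)-\varepsilon$;
- every measure with cell masses close enough to those of $\nu$ lies in $V'$.

A *type* $\tau$ is the set of configurations with given cell masses, and we identify it with the corresponding piecewise constant density. There are polynomially many types, and $\tau$ has volume $|\tau|=e^{-NH(\tau)+O(\ln N)}$. Let $f_\tau$ and $d_\tau$ be the Lebesgue averages of $f$ and $|\nabla f|^2$ over $\tau$. Since $G\ge G_\ell$,
$$d_\tau\le e^{N\mathcal F_\ell(\tau)+O(\ln N)}\mathcal D(f). \tag{19}$$

**Step 2: chaining.** A type is a union of cubes which are permutations of each other, and $f$ is symmetric. The dimension-free Poincaré inequality on a cube shows that the variance of $f$ on $\tau$ is at most $d_\tau$.

Call $\tau$ and $\tau'$ adjacent if they differ by moving one particle to a neighboring cell. They then contain two cubes whose union is a box, and the Poincaré inequality on this box gives $(f_\tau-f_{\tau'})^2\le2(d_\tau+d_{\tau'})$.

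Let $\tau_1$ be a type closest to $\nu^\ell$, and $\kappa=f_{\tau_1}$. As $\mu$ does not charge the grid lines, for $V$ small all types meeting $[V]$ are close to $\mu^\ell$. Following the path, each such type $\tau$ is joined to $\tau_1$ by a chain of $O(N)$ adjacent types on which $\mathcal F_\ell\le\mathcal F(\mu)+h+2\varepsilon$. By (19), for $N$ large,
$$\frac1{|\tau|}\int_\tau(f-\kappa)^2d\mathbf x\le e^{N(\mathcal F(\mu)+h+3\varepsilon)}\mathcal D(f),\qquad|\tau|\le e^{-N(H(\mu)-2\varepsilon)}. \tag{20}$$

**Step 3: the singular weight.** Fix $p$ large. Since $\mu$ has no atom, there are $a,r$ with $pa<\alpha$ such that $\mathcal P(a,r)$ is a neighborhood of $\mu$. Take $L$ from Lemma 5. By (9), we may shrink $V\subset\mathcal P(a,r)$ so that
$$\ln w_N\le N\big(\tfrac\chi2\mathcal E(\mu)+\varepsilon\big)+Y_L\quad\text{on }[V].$$
By Lemma 5, the part of $[V]$ where $Y_L>\varepsilon N$ has $m_N$-measure at most $\exp\big(N(\frac\chi2\mathcal E(\mu)+(3-p)\varepsilon)\big)$. This is at most $e^{-AN}$ if $p$ was chosen large enough.

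On the rest of $[V]$, $w_N\le e^{N(\frac\chi2\mathcal E(\mu)+2\varepsilon)}$. Summing (20) over the types gives the result with $8\varepsilon$ in place of $\varepsilon$. $\square$

**Proposition 14.** *For every $\varepsilon>0$ and every neighborhood $V$ of $\rho_*$,*
$$\mathbb P(\zeta_N>e^{N(\Lambda+\varepsilon)})\to0,\qquad\sup_{t\ge0}\mathbb P\big(\zeta_N>t+e^{\varepsilon N},\ \mu^N\text{ avoids }V\text{ on }[t,t+e^{\varepsilon N}]\big)\to0.$$

*Proof.* For the first claim, let $B=\emptyset$ and $h=\Lambda$. For the second, let $B\subset V$ be a closed ball centered at $\rho_*$ and $h=0$. Set $D=\mathcal P\setminus(\overline{\mathcal O}\cup B)$ and $f_t(\mathbf x)=\mathbb P_{\mathbf x}(\tau_D>t)$. For $t>0$, $f_t$ is symmetric, belongs to the domain of $\mathcal D$ and vanishes outside $[D]$. Moreover $y(t)=\int f_t^2dm_N$ satisfies $y'=-2\mathcal D(f_t)$.

Fix $A>0$. By Proposition 10, each $\mu\in\overline D$ of finite entropy is joined to $V'=\mathcal P\setminus\overline D$ by a polygonal path with $\mathcal F\le\mathcal F(\mu)+h+\varepsilon/8$. Proposition 13 then applies with $\kappa=0$. By Proposition 6, each $\mu\in\overline D$ of infinite entropy has a neighborhood of $m_N$-measure at most $e^{-AN}$. A finite covering of $\overline D$ gives
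$$y(t)\le C\big(e^{N(h+\varepsilon/4)}\mathcal D(f_t)+e^{-AN}\big).$$
Since $y(0)\le m_N[D]\le e^{CN}$, we get $y(s)\le2Ce^{-AN}$ at $s=e^{N(h+\varepsilon/2)}$. Taking $A$ large, the Cauchy–Schwarz inequality and (18) yield
$$\sup_{t\ge0}\mathbb P\big(\mu^N\text{ stays in }D\text{ on }[t,t+s]\big)\le e^{-N}. \tag{21}$$

Let $p_n$ be the probability that $\zeta_N>t+n(s+2)$ and that $\mu^N$ avoids $B$ on $[t,t+n(s+2)]$. A process which leaves $D$ and avoids $B$ visits $\overline{\mathcal O}$. So (21), Proposition 7 and the strong Markov property give $p_{n+1}\le p_n/2+e^{-N}$. We conclude by taking $n=N$. $\square$

## 7 Perspectives

We have determined $t_N$ only at the exponential scale. Its prefactor should involve the family of translates of $\rho^\dagger$. A natural first step would be to decide whether $\rho^\dagger$ is unique and non-degenerate up to symmetries, which we do not know. We also do not prove that $\mathbb E\zeta_N\sim t_N$, nor a rate of convergence in Theorem 2.

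Step 1 in the proof of Theorem 4 is valid on every flat torus, whereas Steps 2 and 3 use the square lattice. It would be interesting to know whether the same rigidity holds for all lattices.

## A The particle system on bounded time intervals

### A.1 Construction and compactness

The weight $w_N$ is bounded below by a positive constant, and it is locally integrable on $E_N$ by Lemma 5. Hence $\mathcal D$ is closable. Its closure is a regular, strongly local Dirichlet form, whose domain is contained in $H^1(\mathbb T^N)$.

By [14, Chapters 4 and 7], it is associated with an $m_N$-symmetric diffusion which can die only by leaving all compact subsets of $E_N$. We remove a properly exceptional set of starting points; it is Lebesgue-null and never visited. The form is invariant under permutations of the particles, and so are the semigroups used above.

For smooth $\varphi$, let $f(\mathbf x)=\langle\mu_{\mathbf x},\varphi\rangle$. Let $Q_N(\mu_{\mathbf x},\varphi)=Q(\mu_{\mathbf x},\varphi)+O(1/N)$ be obtained by deleting the terms $i=j$ from the double sum. Then
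$$\int\nabla f\cdot\nabla g\,dm_N=-\int Q_N(\mu_{\mathbf x},\varphi)\,g\,dm_N\qquad\text{for }g\in C_c^\infty(E_N).$$
To see this, replace $\ln|x|$ by $\frac12\ln(|x|^2+\delta)$ near the origin, integrate by parts, symmetrize, and let $\delta\to0$ by dominated convergence.

The Fukushima decomposition [14, Section 5.5] now shows that
$$M^\varphi_t=\langle\mu_t^N,\varphi_t\rangle-\langle\mu_0^N,\varphi_0\rangle-\int_0^t\big(\langle\mu^N_s,\partial_s\varphi_s\rangle+Q_N(\mu^N_s,\varphi_s)\big)ds, \tag{22}$$
stopped at $\zeta_N$, is a continuous martingale with bracket $\frac2N\int_0^{t\wedge\zeta_N}\langle\mu_s^N,|\nabla\varphi_s|^2\rangle ds$. This holds first for a countable dense family of time-independent functions, and then for all smooth $\varphi(t,x)$ by approximation. The drift and the bracket have bounded rates. So $\mu^N_t$ converges as $t\uparrow\zeta_N$ when $\zeta_N<\infty$, necessarily to a point of $\mathcal C$.

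**Lemma 15.** *The laws of $(\mu^N,\zeta_N)$, over all $N$ and all initial conditions, are tight in $C([0,\infty),\mathcal P)\times[0,\infty]$. For any limit point $(\mu,\zeta)$ as $N\to\infty$, almost surely $\mu$ is a generalized solution on $[0,\zeta)$, and $\mu_\zeta\in\mathcal C$ if $\zeta<\infty$.*

*Proof.* Tightness follows from (22) and the compactness of $\mathcal P$. The martingales vanish as $N\to\infty$. On a Skorokhod representation, (11) follows from Fatou's lemma and the lower semicontinuity of $Q$, first for countably many smooth $\varphi$ and then by density in $C^2$. The last claim holds because $\mathcal C$ is closed. $\square$

### A.2 The mean-field limit

The references [4, 12, 24] do not cover $\chi>8\pi$, so we include a proof of the qualitative statement that we need.

**Proposition 16.** *For every $T>0$, $\mathbb P(\zeta_N>T)\to1$ and $\sup_{t\le T}\mathcal W(\mu_t^N,\rho_t)\to0$ in probability.*

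*Proof.* Since $\rho_t\notin\mathcal C$, by Lemma 15 it suffices to show that a generalized solution $\mu$ starting from $\rho_0$ equals $\rho$. Let $p_\varepsilon$ be the heat kernel, with $\varepsilon\le1$, and set
$$\nu=\mu-\rho,\qquad v=p_\varepsilon*\nu,\qquad b=\nabla G*v,\qquad\varphi=G*p_{2\varepsilon}*\nu,\qquad y=\langle\nu,\varphi\rangle=\|b\|_2^2.$$
Then $\|\nabla b\|_2=\|v\|_2$ and $\nabla\varphi=p_\varepsilon*b$. By Young's inequality,
$$\varepsilon\|\nabla^2\varphi\|_\infty\le C\min(\sqrt y,\sqrt\varepsilon\|v\|_2).$$
The difference $\nabla G-\nabla G*p_{2\varepsilon}$ is the periodization of $-\frac x{2\pi|x|^2}e^{-|x|^2/8\varepsilon}$. So replacing $G$ by $G*p_{2\varepsilon}$ changes $K_{\pm\varphi}(x,x')$ by at most $4\varepsilon\|\nabla^2\varphi\|_\infty p_{2\varepsilon}(x-x')$, including on the diagonal.

We have $y(t+s)-y(t)=2\langle\nu_{t+s}-\nu_t,\varphi_t\rangle+O(s^2)$. With $B=\nabla G*p_{2\varepsilon}*\rho$, the upper right Dini derivative of $y$ therefore satisfies
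$$D^+y\le-2\|v\|_2^2+2\chi\langle\mu,|\nabla\varphi|^2\rangle+2\chi\langle\nu,B\cdot\nabla\varphi\rangle+C\varepsilon\|\nabla^2\varphi\|_\infty(\|v\|_2^2+1).$$
By the inequalities of Jensen and Ladyzhenskaya,
$$\langle\mu,|\nabla\varphi|^2\rangle\le\int(v+p_\varepsilon*\rho)|b|^2\le C\sqrt y\,\|v\|_2^2+Cy.$$
Since $\rho$ is bounded, $B$ is bounded in $C^{1/2}$. Hence $|p_\varepsilon*(B\nu)-Bv|\le C\varepsilon^{1/4}p_{2\varepsilon}*(\mu+\rho)$, and
$$|\langle\nu,B\cdot\nabla\varphi\rangle|\le C\sqrt y\,(\|v\|_2+\varepsilon^{1/4}).$$
As long as $y$ is below a constant independent of $\varepsilon$, we obtain $D^+y\le C(y+\sqrt\varepsilon)$. Since $y(0)=0$, it follows that $y\le C\sqrt\varepsilon$ on bounded time intervals for small $\varepsilon$. Letting $\varepsilon\to0$ gives $\nu=0$. $\square$

## B Two kernel estimates

Let $\omega,Z,k$ and $c$ be as in the proof of Lemma 8. Set $q(y)=(\omega^2-\omega-1)(y)\,y$ for $|y|\le1$, and $q(y)=-y/|y|^2$ otherwise.

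**Lemma 17.** *There is $C>0$ such that, for all $x,y\in\mathbb R^2$,*
$$E(x,y):=k(x,y)-\omega(x)^2\omega(y)^2-Z(x)\cdot q(y)-Z(y)\cdot q(x)\ge-C\big(|x|^2\omega(x)c(y)+|y|^2\omega(y)c(x)\big).$$

*Proof.* By symmetry, and by the definition of $k$ on the diagonal, we may assume that $|x|\le|y|$ and $x\ne y$.

If $|x|\ge1/2$, each term of $E$ is bounded by $C\omega(x)c(y)$, since $\omega(y)\le\omega(x)$.

If $|x|\le1/2$ and $|y|\ge1$, then $E=Z(x)\cdot\big(\frac{x-y}{|x-y|^2}+\frac y{|y|^2}\big)$. The vector in brackets has norm $|x|/(|x-y||y|)\le2|x|/|y|^2$, which suffices.

If $|x|\le1/2$ and $|y|\le1$, write $x=p+se$ and $y=p+te$, with $|e|=1$ and $p\perp e$. Then $k=(s\omega(x)^2-t\omega(y)^2)/(s-t)$, and $E$ is a polynomial in $(|p|^2,s,t)$, symmetric in $(s,t)$. For $p=0$,
$$k=(1-t^2)^2+s(t^3-2t)+O(s^2),\qquad Z(x)\cdot q(y)+Z(y)\cdot q(x)=s(t^3-2t)+O(s^2).$$
So $E|_{p=0}$ is divisible by $s^2$, and by symmetry by $s^2t^2$. The coefficient of $|p|^2$ in $E$ is $-2+4+2=4$. Therefore
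$$E=|p|^2\big(4+O(|y|)\big)+O(s^2t^2)\ge-C|x|^2|y|.\qquad\square$$

**Lemma 18.** *For every smooth probability density $\rho$ on $(\mathbb R/2\pi\mathbb Z)^2$, with $\hat\rho_n=\int e^{-in\cdot x}\rho(dx)$,*
$$\Big|\sum_{n\ne0}\frac{2n_1n_2}{|n|^4}|\hat\rho_n|^2\Big|\le\pi.$$

*Proof.* Let $g_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$ and $\vartheta_t(x)=\sum_je^{-tj^2+ijx}=2\pi\sum_jg_t(x+2\pi j)$. Since $|n|^{-4}=\int_0^\infty te^{-t|n|^2}dt$, the sum equals
$$-2\int_0^\infty t\iint\vartheta_t'(x_1-y_1)\,\vartheta_t'(x_2-y_2)\,\rho(dx)\rho(dy)\,dt.$$
For $0<x<\pi$, $-2g_t'(x)$ is the density of the time at which $x+\sqrt2B$ hits $0$. By the reflection principle, $-\vartheta_t'(x)/\pi$ is the same density restricted to the event that $0$ is hit before $\pi$. Hence $|\vartheta_t'|\le2\pi|g_t'|$ on $[-\pi,\pi]$. For non-zero $x\in[-\pi,\pi]^2$, we conclude that
$$2\int_0^\infty t\,|\vartheta'_t(x_1)\vartheta'_t(x_2)|\,dt\le\frac\pi2|x_1x_2|\int_0^\infty t^{-2}e^{-|x|^2/4t}dt=\frac{2\pi|x_1x_2|}{|x|^2}\le\pi.\qquad\square$$
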